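\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\rhohyp}{\rho_{hyp}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
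\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\begin{document}

\title[Flexing closed hyperbolic 3-manifolds]{Flexing closed hyperbolic 3-manifolds with orientation reversing symmetries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed hyperbolic 3-manifold flexes whenever it is amphichiral and has even first Betti number: its hyperbolic structure lies in a non-compact connected family of convex projective structures. No rigidity hypothesis and no totally geodesic surface is required. This explains the deformations of the manifold Vol3, which Cooper, Long and Thistlethwaite discovered by computer. We bound the dimension of the family from below in terms of the fixed set of a symmetry, and obtain similar deformations in complex hyperbolic 3-space and real hyperbolic 4-space. As an application we find closed hyperbolic 3-manifolds that contain no immersed totally geodesic surface and have deformation spaces of arbitrarily large dimension.
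\end{abstract}

\maketitle

Throughout this paper $M$ is a closed, connected, oriented hyperbolic 3-manifold, $\Gamma$ is its fundamental group, and $\rhohyp:\Gamma\to\SO_0(3,1)$ is its holonomy. A \emph{convex projective structure} on $M$ identifies $M$ with the quotient of a properly convex domain in $\RP^3$ by a discrete group of projective transformations. These structures form a deformation space $\B(M)$, and the Klein model makes the hyperbolic structure a point of it. We write $\B_0(M)$ for the connected component of this point. Following Cooper--Long--Thistlethwaite \cite{CLT2}, we say that $M$ \emph{flexes} if $\B_0(M)$ contains other points.

The classical reason for a manifold to flex is that it contains a two-sided embedded totally geodesic surface, along which it can be bent \cite{JM}. In \cite{CLT1,CLT2}, Cooper--Long--Thistlethwaite searched several thousand small closed manifolds by computer. Nearly all of them were rigid. A few dozen appeared to flex, and for a number of these the deformations were then written down exactly. The smallest example is the manifold Vol3, which is non-Haken and so cannot be bent. These calculations prove that the deformations exist, but give no reason for their existence. They raise the problem of finding a property of a closed manifold, other than the presence of a totally geodesic surface, that forces it to flex and that accounts for Vol3.

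We solve this problem. Recall that $M$ is \emph{amphichiral} if it has an orientation reversing self-homeomorphism.

\begin{theorem}\label{mainthm}
Let $M$ be a closed oriented hyperbolic 3-manifold. If $M$ is amphichiral and its first Betti number is even, then $M$ flexes. In fact, $\B_0(M)$ is non-compact.
\end{theorem}

In particular, every amphichiral hyperbolic rational homology sphere flexes, and Vol3 is such a manifold. Theorem \ref{mainthm} is deduced from the following quantitative statement. The assumption on the order is mild, since every orientation reversing isometry has an odd power that satisfies it.

\begin{theorem}\label{mainthm2}
Let $\phi$ be an orientation reversing isometry of $M$ whose order $n$ is a power of $2$, and suppose that $\chi(\Fix\phi)\neq0$. Let
$$d=\begin{cases}\frac32\,|\chi(\Fix\phi)| & \text{if } n=2,\\[2pt] \frac12\,|\chi(\Fix\phi)| & \text{if } n\geq4.\end{cases}$$
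Then $\B_0(M)$ is non-compact, and has dimension at least $d$ at the hyperbolic structure.
\end{theorem}

The proof applies equally well to two groups of rank one.

\begin{theorem}\label{rankone}
\begin{enumerate}
\item Under the hypotheses of Theorem \ref{mainthm2}, the space of conjugacy classes of convex cocompact representations $\Gamma\to\PU(3,1)$ has dimension at least $d$ at $[\rhohyp]$.
\item Suppose that $M$ has an orientation reversing isometric involution whose fixed set is non-empty and consists of $p$ points and a (possibly empty) surface $F$. Then the space of conjugacy classes of convex cocompact representations $\Gamma\to\SO_0(4,1)$ has dimension at least $p-\chi(F)\geq2$ at $[\rhohyp]$.
\end{enumerate}
\end{theorem}

Symmetry has been used to produce deformations before. The closest result is due to Ballas \cite{Bal1}, who built on work of Heusener--Porti \cite{HP} to show that branched covers of large degree of an amphichiral knot flex, provided that the knot complement satisfies certain infinitesimal rigidity hypotheses. Kapovich \cite{Kap} and Choi--Hodgson--Lee \cite{CHL} deformed reflection orbifolds by counting parameters. Scannell \cite{Sc} found infinitesimal deformations of the Fibonacci manifolds in $\SO_0(4,1)$, and Monroe \cite{Mon} has recently extended bending to branched totally geodesic complexes. Theorems \ref{mainthm}--\ref{rankone} need neither a rigidity hypothesis nor a totally geodesic piece, and they produce actual deformations. They do not classify the manifolds that flex: they say nothing about chiral manifolds, or about symmetries that act freely.

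Our argument shares some ingredients with Ballas' construction of convex projective structures on cusped manifolds \cite{Bal2} (see also \cite{BDL}). There, representations are restricted to the boundary tori, and the image of the restriction map is intersected with a slice in the representation variety of those tori. The intersection is analyzed using the splitting $\mathfrak{sl}(4,\R)=\so(3,1)\oplus\vv$, and a holonomy principle converts its points into structures. Ballas also uses orientation reversing symmetries to decompose the cohomology of the tori.

We work with a $\phi$-invariant Heegaard surface, as in Casson's construction \cite{AM}, and our slice is a manifold of symmetric characters of that surface. In the full character variety the two handlebodies have complementary dimensions. Inside the slice their dimensions add up to $d$ more than the dimension of the slice. The intersection is transverse in the $\so(3,1)$ directions, by Weil rigidity. In \cite{Bal2} the remaining directions are controlled by assuming infinitesimal rigidity. We use instead that projective duality acts on them by $-1$. The Borsuk--Ulam theorem then gives deformations, and an argument of Conner--Floyd \cite{CF} gives non-compactness. The excess $d$ is computed from Lefschetz numbers. This is a well known way to detect cohomology (see \cite{Ro}), and a related count for orbifolds appears in \cite{Po}.

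Besides Vol3, we apply these theorems to cyclic branched covers of amphichiral knots (Corollary \ref{knots}) and to the Fibonacci manifolds (Corollary \ref{fibonacci}). We also show that deformation spaces can be arbitrarily large when there is nothing to bend along, even in a finite cover (Theorem \ref{large}).

\subsection*{Organization of the paper}
Section \ref{background} collects the facts we need about convex projective structures and character varieties. Section \ref{cohomology} computes the action of a symmetry on twisted cohomology. Section \ref{slice} constructs the slice. Section \ref{intersection} contains the intersection argument and the proofs of Theorems \ref{mainthm}--\ref{rankone}. Section \ref{examples} is devoted to examples.

\section{Convex projective structures and characters}\label{background}

\subsection{The deformation space}
Two marked convex projective structures give the same point of $\B(M)$ if they differ by a projective isomorphism that respects the markings up to homotopy. The holonomy of a structure has a unique lift to $\SL(4,\R)$ that preserves a convex cone over the domain, and we always use this lift. The following theorem combines the openness theorem of Koszul \cite{Ko} with the closedness theorem \cite{Ben3} and the Zariski density theorem \cite{Ben1,Ben2} of Benoist, together with Mostow rigidity.

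\begin{theorem}\label{holonomy}
Let $\mathcal C$ be the connected component of $[\rhohyp]$ in the quotient $\Hom(\Gamma,\SL(4,\R))/\PGL(4,\R)$.
\begin{enumerate}
\item The holonomy map is a homeomorphism from $\B_0(M)$ onto $\mathcal C$.
\item Every class in $\mathcal C$ other than $[\rhohyp]$ consists of representations with Zariski dense image in $\SL(4,\R)$.
\end{enumerate}
\end{theorem}

\subsection{Three target groups}\label{targets}
Let $J=\operatorname{diag}(1,1,1,-1)$, and regard $\Isom(\HH^3)$ as the subgroup of $\operatorname{O}(3,1)$ preserving each sheet of the hyperboloid. Let $\vv$ be the module of traceless $J$-self-adjoint $4\times4$ matrices, so that $\operatorname{Sym}^2\R^{3,1}\cong\vv\oplus\R$. We treat three cases at once. Each consists of a group $G\supset\SO_0(3,1)$, a group $\widehat G$ acting on $G$ by conjugation, an involution $\iota$ of $G$, and a module $V$:
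$$\begin{array}{c|c|c|c}
G & \widehat G & \iota(A) & V\\ \hline
\SL(4,\R) & \PGL(4,\R) & J(A^t)^{-1}J & \vv\\
\PU(3,1) & \PU(3,1) & \overline A & i\vv\cong\vv\\
\SO_0(4,1) & \SO_0(4,1) & RAR & \R^{3,1}
\end{array}$$
Here $R$ is the reflection of $\R^{4,1}$ in $\R^{3,1}$. In each case $\Isom(\HH^3)$ acts on $G$ by conjugation, this action commutes with $\iota$, and $\iota$ fixes $\SO_0(3,1)$ pointwise. The Lie algebra of $G$ splits as an $\Isom(\HH^3)$-module,
\begin{equation}\label{splitting}
\g=\so(3,1)\oplus V,
\end{equation}
and $\iota$ acts by $+1$ on the first summand and by $-1$ on the second.

\subsection{Character varieties}
Call a representation into $\SL(4,\R)$ \emph{good} if it is absolutely irreducible. Call a representation into $\PU(3,1)$ or $\SO_0(4,1)$ \emph{good} if its image is non-elementary and has trivial centralizer. The good representations of a finitely generated group form an open set on which $\widehat G$ acts freely and properly (compare \cite[\S1]{JM}). For a compact connected manifold $N$, let $X(N)$ be the quotient by $\widehat G$ of the set of good representations $\pi_1N\to G$. This is a real analytic space, and dimension always means dimension in this sense.

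The representation $\rhohyp$ is good in all three cases. Indeed, it is absolutely irreducible on $\R^4$. In the rank one cases, an element of $G$ that centralizes its image fixes $\HH^3$ pointwise and is therefore trivial. For $G=\SL(4,\R)$, Theorem \ref{holonomy}(2) shows that $\mathcal C$ is the component of $[\rhohyp]$ in $X(M)$.

If $N$ is a handlebody or a closed oriented surface, then $X(N)$ is an analytic manifold whose tangent space at $[\rho]$ is $H^1(N;\g)$, with coefficients twisted by $\operatorname{Ad}\rho$. For handlebodies this holds because $\pi_1N$ is free, and for surfaces it is proved in \cite{Go}.

\section{Symmetries and twisted cohomology}\label{cohomology}

From now on all coefficients are twisted by $\rhohyp$. Since $\rhohyp$ is good we have $H^0(M;\g)=0$, and Weil's rigidity theorem \cite{We} says that $H^1(M;\so(3,1))=0$. Poincar\'e duality gives $H^3(M;\g)=0$ and $H^2(M;\so(3,1))=0$. Thus
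\begin{equation}\label{weil}
H^*(M;\g)=H^1(M;V)\oplus H^2(M;V).
\end{equation}

An isometry $\psi$ of $M$ lifts to an element $\tilde\psi\in\Isom(\HH^3)$ normalizing $\Gamma$. It acts on the flat bundle $(\HH^3\times V)/\Gamma$ by $[x,v]\mapsto[\tilde\psi x,\tilde\psi v]$, and this does not depend on the lift. Hence $\psi$ acts on $H^*(M;V)$. Let $L(\psi)=\sum_i(-1)^i\tr(\psi\mid H^i(M;V))$.

\begin{lemma}\label{lefschetz}
We have $L(\psi)=\sum_C\chi(C)\,t_C$, where $C$ runs over the components of $\Fix\psi$ and $t_C$ is the trace on $V$ of a lift of $\psi$ that fixes a point above $C$. In particular, $L(\psi)=0$ if $\psi$ preserves orientation.
\end{lemma}

\begin{proof}
Take a $\psi$-invariant triangulation, subdivided so that every simplex preserved by $\psi$ is fixed pointwise. The alternating sum of traces can be computed on twisted simplicial cochains. There only the fixed simplices contribute, and a $k$-simplex in $C$ contributes $(-1)^kt_C$. If $\psi$ preserves orientation, then $\Fix\psi$ is either $M$ or a union of circles, so every $\chi(C)$ vanishes.
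\end{proof}

Now let $\phi$ be an orientation reversing isometry whose order $n$ is a power of $2$. For $\epsilon=\pm1$, let $H^i(M;V)^\epsilon$ denote the $\epsilon$-eigenspace of $\phi$, and set
$$e_\epsilon=\dim H^1(M;V)^\epsilon-\dim H^2(M;V)^\epsilon.$$

\begin{proposition}\label{excess}
We have $e_{-1}=-e_{+1}$. The common absolute value $e$ of these numbers is as follows.
\begin{enumerate}
\item If $V=\vv$, then $e=\frac32|\chi(\Fix\phi)|$ for $n=2$, and $e=\frac12|\chi(\Fix\phi)|$ for $n\geq4$.
\item If $V=\R^{3,1}$, $n=2$, and $\Fix\phi$ consists of $p$ points and a surface $F$, then $e=p-\chi(F)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The projection onto the $\epsilon$-eigenspace is $\frac1n\sum_{j=0}^{n-1}\epsilon^j\phi^j$. The even powers of $\phi$ preserve orientation, so \eqref{weil} and Lemma \ref{lefschetz} give
\begin{equation}\label{average}
e_\epsilon=-\frac{\epsilon}{n}\sum_{\substack{0<j<n\\ j\text{ odd}}}L(\phi^j).
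\end{equation}
This proves the first assertion. All odd powers of $\phi$ generate the same group, so they have the same fixed set.

Consider a lift $\tilde\phi$ that fixes a point of $\HH^3$. It has order exactly $n$, because $\Gamma$ is torsion-free. Its eigenvalues on $\R^{3,1}$ are $1,-1,e^{i\theta},e^{-i\theta}$ for some $\theta$. If $e^{i\theta}=1$ it is a reflection, and otherwise its fixed point is isolated. For odd $j$ we compute
$$\tr(\tilde\phi^j\mid\R^{3,1})=2\cos j\theta,\qquad
\tr(\tilde\phi^j\mid\vv)=\tfrac12\big((\tr\tilde\phi^j)^2+\tr\tilde\phi^{2j}\big)-1=1+2\cos2j\theta.$$

Suppose that $n=2$. Then $\theta=0$ along fixed surfaces and $\theta=\pi$ at isolated fixed points. For $V=\vv$ both traces equal $3$, so $L(\phi)=3\chi(\Fix\phi)$. For $V=\R^{3,1}$ we get $L(\phi)=2\chi(F)-2p$. Each component of $F$ is a closed hyperbolic surface, so $\chi(F)\leq0$. Both formulas for $n=2$ now follow from \eqref{average}.

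Suppose that $n\geq4$. Then $e^{i\theta}$ is a primitive $n$-th root of unity at every fixed point, so $\Fix\phi$ is finite. The mean of $\cos2j\theta$ over the odd $j$ between $0$ and $n$ is $-1$ if $n=4$, and $0$ if $n\geq8$. The mean trace on $\vv$ is therefore $-1$ at every fixed point if $n=4$, and $+1$ at every fixed point if $n\geq8$. There are $n/2$ terms in \eqref{average}, so $e=\frac12\#\Fix\phi$.
\end{proof}

We close this section by relating the fixed set to the first Betti number.

\begin{lemma}\label{parity}
The number $\chi(\Fix\phi)$ is even. If $b_1(M)$ is even, then $\chi(\Fix\phi)\equiv2\pmod4$.
\end{lemma}

\begin{proof}
Let $t$ be the trace of $\phi$ on $H^1(M;\mathbb Q)$. Since $\phi$ has finite order and reverses orientation, Poincar\'e duality shows that its traces on $H^2$ and $H^3$ are $-t$ and $-1$. The Lefschetz formula with trivial coefficients gives $\chi(\Fix\phi)=2-2t$. The characteristic polynomial of $\phi$ on $H^1(M;\mathbb Q)$ is a product of factors $x\pm1$ and $x^{2^r}+1$ with $r\geq1$. For each factor, the degree and the sum of the roots have the same parity. Hence $t\equiv b_1(M)\pmod2$.
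\end{proof}

\section{The symmetric slice}\label{slice}

Fix $\phi$ as in Section \ref{cohomology}, and assume that $e>0$. Choose a $\phi$-invariant triangulation of $M$. Let $H_1$ be the simplicial neighborhood of its 1-skeleton in the second barycentric subdivision, and let $H_2$ be the closure of the complement. This gives a Heegaard splitting $M=H_1\cup_\Sigma H_2$ in which $\phi$ preserves each handlebody.

The maps $\pi_1\Sigma\to\pi_1H_i\to\Gamma$ are surjective, so $\rhohyp$ pulls back to good representations of $\pi_1H_i$ and $\pi_1\Sigma$. We keep the same name for them. The restriction maps $X(H_i)\to X(\Sigma)$ are embeddings onto closed analytic submanifolds, and we identify $X(H_i)$ with its image. Van Kampen's theorem gives
\begin{equation}\label{casson}
X(M)=X(H_1)\cap X(H_2)\subset X(\Sigma).
\end{equation}

Two transformations act on all the spaces in \eqref{casson}. The first is $\iota$, which acts by $[\rho]\mapsto[\iota\circ\rho]$. To define the second, fix a lift $\tilde\phi\in\Isom(\HH^3)$, let $c$ be the automorphism of $G$ given by conjugation by $\tilde\phi$, and set
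$$\sigma[\rho]=[c\circ\rho\circ\phi_*^{-1}].$$
Here $\phi_*$ is the outer automorphism induced by $\phi$. The automorphism $c^2$ is inner, because $\tilde\phi^2\in\SO_0(3,1)$. Since $n$ is even, it follows that $\sigma^n$ is the identity. The maps $\sigma$ and $\iota$ are analytic, commute with each other, and fix $[\rhohyp]$. On the tangent spaces $H^1(\Sigma;\g)$ and $H^1(H_i;\g)$ at this point, $\sigma$ induces the natural action of $\phi$, and $\iota$ acts on the coefficients as in \eqref{splitting}.

By Proposition \ref{excess} there is a sign $\epsilon$ with $e_\epsilon=e$. Let
$$\tau=\begin{cases}\sigma&\text{if }\epsilon=+1,\\ \sigma\iota&\text{if }\epsilon=-1.\end{cases}$$
This is an analytic diffeomorphism of finite order, so the components of its fixed set are closed analytic submanifolds. The \emph{slice} $\Sc$ is the component of $[\rhohyp]$ in the fixed set of $\tau$ on $X(\Sigma)$. Similarly, let $\K_i\subset\Sc$ be the component of $[\rhohyp]$ in the fixed set of $\tau$ on $X(H_i)$. All three manifolds are $\iota$-invariant, and $\K_1\cap\K_2$ is a closed subset of $X(M)$.

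\begin{proposition}\label{tangent}
At $[\rhohyp]$ there are $\iota$-equivariant isomorphisms
$$T\K_1\cap T\K_2\cong H^1(M;V)^\epsilon,\qquad T\Sc/(T\K_1+T\K_2)\cong H^2(M;V)^\epsilon.$$
In particular, $\iota$ acts by $-1$ on both spaces, and $\dim\K_1+\dim\K_2-\dim\Sc=e$.
\end{proposition}

\begin{proof}
We have $H^0(\Sigma;\g)=0$ because $\rhohyp$ is good, and $H^2(H_i;\g)=0$ because $H_i$ is a handlebody. The Mayer--Vietoris sequence therefore contains the exact sequence
$$0\to H^1(M;\g)\to H^1(H_1;\g)\oplus H^1(H_2;\g)\to H^1(\Sigma;\g)\to H^2(M;\g)\to0.$$
It is equivariant for $\iota$. It is also equivariant for $\phi$, because $\phi$ preserves each handlebody. Taking the invariants of the finite group generated by $\tau$ preserves exactness. The two middle terms then become $T\K_1\oplus T\K_2$ and $T\Sc$. By \eqref{weil} the two outer terms have coefficients in $V$, where $\iota$ acts by $-1$ and $\tau$ acts as $\epsilon\phi$. Their invariants are thus $H^1(M;V)^\epsilon$ and $H^2(M;V)^\epsilon$.
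\end{proof}

\section{The intersection argument}\label{intersection}

The goal of this section is the following statement about characters, which holds for each of the three groups in Section \ref{targets}.

\begin{theorem}\label{repthm}
Let $\phi$ be an orientation reversing isometry of $M$ whose order is a power of $2$, and suppose that the number $e$ of Proposition \ref{excess} is positive.
\begin{enumerate}
\item The space $X(M)$ has dimension at least $e$ at $[\rhohyp]$.
\item If the component of $[\rhohyp]$ in $X(M)$ is compact, then it contains a second fixed point of $\iota$.
\end{enumerate}
\end{theorem}

We first explain how the results of the introduction follow.

\begin{proof}[Proof of Theorems \ref{mainthm}--\ref{rankone}, assuming Theorem \ref{repthm}]
We begin with Theorem \ref{mainthm2}. Take $G=\SL(4,\R)$. By Proposition \ref{excess}(1) we have $e=d>0$. The dimension bound then follows from Theorems \ref{repthm}(1) and \ref{holonomy}(1). Suppose that $\B_0(M)\cong\mathcal C$ were compact. By Theorem \ref{repthm}(2), some $[\rho]\in\mathcal C$ other than $[\rhohyp]$ would be fixed by $\iota$. Such a $\rho$ is conjugate to its dual, so it preserves a non-degenerate bilinear form. Its image is then not Zariski dense, which contradicts Theorem \ref{holonomy}(2).

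For Theorem \ref{mainthm}, Mostow rigidity provides an orientation reversing isometry of $M$. It has finite order, so an odd power $\phi$ of it has order a power of $2$. Lemma \ref{parity} gives $\chi(\Fix\phi)\neq0$, and Theorem \ref{mainthm2} applies.

For Theorem \ref{rankone}, recall that convex cocompactness is an open condition in a group of rank one (see, for instance, \cite{GW}), and that $\rhohyp$ is convex cocompact. The two dimension bounds therefore follow from Theorem \ref{repthm}(1) and the two parts of Proposition \ref{excess}. Finally, $p-\chi(F)$ is positive when the fixed set is non-empty. It has the same parity as $\chi(\Fix\phi)=p+\chi(F)$, so it is even by Lemma \ref{parity}.
\end{proof}

\subsection{Proof of Theorem \ref{repthm}}
We do not know that $\K_1$ and $\K_2$ meet transversely. The next lemma shows that the involution makes this unnecessary.

\begin{lemma}\label{keylemma}
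Let $\iota$ be an analytic involution of a connected real analytic manifold $Y$. Let $K_1$ and $K_2$ be connected, closed, $\iota$-invariant analytic submanifolds, and let $y\in K_1\cap K_2$ be a fixed point. Suppose that $\iota$ acts by $-1$ on both
$$A=T_yK_1\cap T_yK_2\quad\text{and}\quad B=T_yY/(T_yK_1+T_yK_2),$$
and that $e=\dim A-\dim B$ is positive. Then:
\begin{enumerate}
\item $K_1\cap K_2$ has dimension at least $e$ at $y$;
\item if the component $Z$ of $y$ in $K_1\cap K_2$ is compact, then $\iota$ fixes another point of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $N=T_yY/T_yK_2$. The natural map $T_yK_1\to N$ has kernel $A$ and cokernel $B$. Choose invariant splittings $T_yK_1=A\oplus A'$ and $N=B\oplus N'$ such that this map takes $A'$ isomorphically onto $N'$.

(1) Choose an analytic map from a neighborhood of $y$ in $Y$ to $N$ that vanishes on $K_2$ and whose derivative at $y$ is the quotient map. Averaging over $\iota$ makes it equivariant and preserves both properties. It is a submersion at $y$, so its zero set near $y$ is exactly $K_2$. By averaging we also obtain an equivariant analytic chart that identifies a neighborhood of $y$ in $K_1$ with a neighborhood of $0$ in $T_yK_1$. Near $y$, the set $K_1\cap K_2$ is thus the zero set of an equivariant analytic map
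$$(f_B,f_{N'}):A\oplus A'\to B\oplus N'.$$
By the implicit function theorem, the solutions of $f_{N'}=0$ near the origin form the graph of an analytic map $h:A\to A'$. This map is equivariant because it is unique. Let $\kappa(a)=f_B(a,h(a))$. Then $\kappa^{-1}(0)$ parameterizes $K_1\cap K_2$ near $y$. Since $\iota=-1$ on $A$ and on $B$, we have
$$\kappa(-a)=-\kappa(a).$$

Let $D$ be the intersection of $\kappa^{-1}(0)$ with a small punctured ball about $0$, and suppose for contradiction that $\dim D<e$. The set $D$ is bounded and semianalytic, so it is a finite union of analytic manifolds of dimension at most $e-1$ \cite{BiM}. By Sard's theorem there is a linear map $\ell:A\to\R^{e-1}$ whose restriction to each of these manifolds has $0$ as a regular value. Then $D\cap\ker\ell$ is a bounded semianalytic set of dimension at most zero, so it is finite. On the other hand, $(\kappa,\ell):A\to B\oplus\R^{e-1}$ is odd, and its target has dimension $\dim A-1$. By the Borsuk--Ulam theorem it vanishes somewhere on every small sphere about $0$. This is a contradiction.

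(2) Suppose that $Z$ is compact and that $y$ is its only fixed point. Analytic sets are locally connected, so $Z$ is open in $K_1\cap K_2$. Choose an invariant tubular neighborhood of $K_2$ in $Y$. Then choose an invariant, relatively compact, open neighborhood $U$ of $Z$ in $K_1$ whose closure lies in the tubular neighborhood and meets $K_2$ only in $Z$. Let $E\to\overline U$ be the pullback of the normal bundle of $K_2$ by the tubular projection. The normal coordinate is an equivariant section $s$ of $E$ with zero set $Z$. We have $\dim U-\operatorname{rank}E=e$, and the derivative of $s$ at $y$ is the natural map $T_yK_1\to N$.

We make $s$ transverse to the zero section in two steps. First, let $\lambda:T_yK_1\to N$ be a linear map that vanishes on $A'$ and takes $A$ onto $B$. It is equivariant. Using an equivariant chart and trivialization at $y$ and an invariant bump function, add a small positive multiple of $\lambda$ to $s$. The new section is equivariant, vanishes at $y$, and has surjective derivative there. The $+1$-eigenspace of $\iota$ in $T_yK_1$ lies in $A'$, so the section has not changed on the fixed set of $\iota$. Hence $y$ is still its only fixed zero.

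The section is now transverse near $y$, and its remaining zeros lie in a compact subset of $U$ on which $\iota$ acts freely. Apply the transversality theorem in the quotient of a neighborhood of this subset. We obtain a small equivariant perturbation, supported away from the fixed set and from $\partial U$, that is transverse to the zero section everywhere.

The zero set of this section is a closed manifold of dimension $e\geq1$ on which $\iota$ has exactly one fixed point. As observed by Conner--Floyd \cite{CF}, this is impossible. Indeed, remove a small invariant open ball about the fixed point and divide by $\iota$. The result is a compact $e$-manifold $W$ with boundary $\RP^{e-1}$. The class $w\in H^1(W;\Z/2)$ of the double cover restricts to the class of the cover $S^{e-1}\to\RP^{e-1}$. Thus $w^{e-1}$ evaluates non-trivially on $[\partial W]$, although $[\partial W]$ vanishes in $H_{e-1}(W;\Z/2)$.
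\end{proof}

\begin{proof}[Proof of Theorem \ref{repthm}]
By Proposition \ref{tangent}, Lemma \ref{keylemma} applies with $Y=\Sc$, $K_i=\K_i$ and $y=[\rhohyp]$. Since $\K_1\cap\K_2\subset X(M)$, part (1) follows. The component $Z$ of $[\rhohyp]$ in $\K_1\cap\K_2$ is a closed subset of the component of $[\rhohyp]$ in $X(M)$. If the latter is compact then so is $Z$, and part (2) follows.
\end{proof}

\section{Examples}\label{examples}

\subsection{The manifold Vol3}
The manifold Vol3 is the third entry in the census of Hodgson--Weeks \cite{HW}, where it is recorded to be amphichiral with first homology $\Z/3\oplus\Z/6$. It is non-Haken \cite{Re}. Theorem \ref{mainthm} shows that it flexes and that $\B_0(\mathrm{Vol3})$ is non-compact, with no further calculation. The variety of representations found in \cite{CLT1} is one-dimensional, so the bound $d\geq1$ of Theorem \ref{mainthm2} is attained.

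\subsection{Branched covers}
For a hyperbolic knot $K\subset S^3$, let $M_q(K)$ be the $q$-fold cyclic branched cover. By the orbifold theorem \cite{BLP}, it is hyperbolic for $q\geq4$. The following corollary should be compared with \cite{Bal1}, where the knot must satisfy rigidity hypotheses and $q$ must be large.

\begin{corollary}\label{knots}
If $K$ is an amphichiral hyperbolic knot and $q\geq4$ is a prime power, then $M_q(K)$ flexes, and $\B_0(M_q(K))$ is non-compact.
\end{corollary}

\begin{proof}
An orientation reversing homeomorphism of $(S^3,K)$ preserves the kernel of the map $\pi_1(S^3\setminus K)\to\Z/q$, so it lifts to $M_q(K)$. A cyclic branched cover of a knot of prime power degree is a rational homology sphere. Now apply Theorem \ref{mainthm}.
\end{proof}

When $K$ is the figure-eight knot, the $M_q(K)$ are the Fibonacci manifolds. Scannell \cite{Sc} showed that they have non-trivial infinitesimal deformations in $\SO_0(4,1)$. For odd $q$ we obtain actual deformations.

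\begin{corollary}\label{fibonacci}
Let $K$ be the figure-eight knot and let $q\geq5$ be odd. Then the space of conjugacy classes of convex cocompact representations $\pi_1M_q(K)\to\SO_0(4,1)$ has dimension at least $2$ at $[\rhohyp]$.
\end{corollary}

\begin{proof}
The figure-eight knot is invariant under an orientation reversing involution of $S^3$ that has two fixed points, both on the knot. Near one of them there are coordinates $(t,z)\in\R\times\mathbb C$ in which $K=\{z=0\}$ and the involution is $(t,z)\mapsto(-t,-z)$. The branched cover is given locally by $z=u^q$. Since $q$ is odd, the involution has a lift given locally by $(t,u)\mapsto(-t,-u)$. The square of this lift is a deck transformation that is the identity on an open set, so it is the identity.

The lift has a fixed point, so it induces an automorphism of order two of the fundamental group based at that point. By Mostow rigidity this automorphism is conjugation by an orientation reversing isometry of $\HH^3$. The square of that isometry centralizes a lattice and is therefore trivial. The isometry thus has a fixed point, and it descends to an involution of $M_q(K)$ to which Theorem \ref{rankone}(2) applies.
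\end{proof}

\subsection{Large deformation spaces}
Bending along many disjoint totally geodesic surfaces produces deformation spaces of large dimension. Our last result shows that such surfaces are not needed.

\begin{theorem}\label{large}
There are closed hyperbolic 3-manifolds $M_j$, none of which contains an immersed totally geodesic surface, such that the dimension of $\B_0(M_j)$ at the hyperbolic structure tends to infinity.
\end{theorem}

\begin{proof}
Let $M$ be the $4$-fold cyclic branched cover of the figure-eight knot. It contains no immersed totally geodesic surface \cite{Sc}, and so neither does any finite cover of it. It is an amphichiral rational homology sphere. By Lemma \ref{parity} it has an orientation reversing isometry $\phi$, of order $n$ a power of $2$, with a fixed point. Let $\tilde\phi$ be a lift that fixes a point of $\HH^3$, and let $\Lambda=\langle\Gamma,\tilde\phi\rangle$. Then $\tilde\phi$ has order $n$ and $\Lambda/\Gamma\cong\Z/n$.

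We first find finite quotients of $\Lambda$ in which $\tilde\phi$ has a large centralizer. The group $\Lambda$ is a finitely generated subgroup of $\GL(4,\R)$, so it embeds in $\GL(4,\Z_\ell)$ for some prime $\ell$ \cite{Ca}. Its closure $\overline\Lambda$ is an $\ell$-adic Lie group. The Lie algebra of $\overline\Lambda$ is not solvable, because $\Lambda$ is not virtually solvable. An automorphism of finite order of a non-solvable Lie algebra in characteristic zero fixes a non-zero vector \cite{BoM}. Exponentiating small multiples of a vector fixed by $\operatorname{Ad}\tilde\phi$ shows that $\tilde\phi$ has infinite centralizer in $\overline\Lambda$. Hence the order of its centralizer in the reduction of $\Lambda$ modulo $\ell^j$ tends to infinity with $j$.

Let $\Gamma_j$ consist of the elements of $\Gamma$ that are trivial modulo $\ell^j$. This is a normal subgroup of finite index in $\Lambda$. Let $C_j$ be the centralizer of $\tilde\phi$ in $\Lambda/\Gamma_j$. Since $\Lambda/\Gamma$ is abelian, every element of $\Lambda$ that commutes with $\tilde\phi$ modulo $\ell^j$ maps into $C_j$. Therefore $|C_j|\to\infty$.

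The group $\Lambda/\Gamma_j$ acts on $M_j=\HH^3/\Gamma_j$. Its point stabilizers have order at most $n$, because finite subgroups of $\Lambda$ inject into $\Lambda/\Gamma$. The element $\tilde\phi$ induces an orientation reversing isometry $\phi_j$ of order $n$. The set $\Fix\phi_j$ is non-empty and $C_j$-invariant, so it has at least $|C_j|/n$ points. It is finite, because $M_j$ contains no totally geodesic surface. Theorem \ref{mainthm2} now shows that $\B_0(M_j)$ has dimension at least $|C_j|/2n$ at the hyperbolic structure.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} S.~Akbulut and J.~D. McCarthy, \emph{Casson's invariant for oriented homology 3-spheres}, Mathematical Notes 36, Princeton University Press, 1990.

\bibitem{Bal1} S.~A. Ballas, \emph{Deformations of noncompact projective manifolds}, Algebr. Geom. Topol. 14 (2014), 2595--2625.

\bibitem{Bal2} S.~A. Ballas, \emph{Constructing convex projective 3-manifolds with generalized cusps}, arXiv:1805.09274.

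\bibitem{BDL} S.~A. Ballas, J.~Danciger and G.-S. Lee, \emph{Convex projective structures on nonhyperbolic three-manifolds}, Geom. Topol. 22 (2018), 1593--1646.

\bibitem{Ben1} Y.~Benoist, \emph{Automorphismes des c\^ones convexes}, Invent. Math. 141 (2000), 149--193.

\bibitem{Ben2} Y.~Benoist, \emph{Convexes divisibles II}, Duke Math. J. 120 (2003), 97--120.

\bibitem{Ben3} Y.~Benoist, \emph{Convexes divisibles III}, Ann. Sci. \'Ecole Norm. Sup. (4) 38 (2005), 793--832.

\bibitem{BiM} E.~Bierstone and P.~D. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. Inst. Hautes \'Etudes Sci. 67 (1988), 5--42.

\bibitem{BLP} M.~Boileau, B.~Leeb and J.~Porti, \emph{Geometrization of 3-dimensional orbifolds}, Ann. of Math. (2) 162 (2005), 195--290.

\bibitem{BoM} A.~Borel and G.~D. Mostow, \emph{On semi-simple automorphisms of Lie algebras}, Ann. of Math. (2) 61 (1955), 389--405.

\bibitem{Ca} J.~W.~S. Cassels, \emph{An embedding theorem for fields}, Bull. Austral. Math. Soc. 14 (1976), 193--198.

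\bibitem{CHL} S.~Choi, C.~D. Hodgson and G.-S. Lee, \emph{Projective deformations of hyperbolic Coxeter 3-orbifolds}, Geom. Dedicata 159 (2012), 125--167.

\bibitem{CF} P.~E. Conner and E.~E. Floyd, \emph{Differentiable periodic maps}, Springer, 1964.

\bibitem{CLT1} D.~Cooper, D.~D. Long and M.~B. Thistlethwaite, \emph{Computing varieties of representations of hyperbolic 3-manifolds into $\SL(4,\R)$}, Experiment. Math. 15 (2006), 291--305.

\bibitem{CLT2} D.~Cooper, D.~D. Long and M.~B. Thistlethwaite, \emph{Flexing closed hyperbolic manifolds}, Geom. Topol. 11 (2007), 2413--2440.

\bibitem{Go} W.~M. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984), 200--225.

\bibitem{GW} O.~Guichard and A.~Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012), 357--438.

\bibitem{HP} M.~Heusener and J.~Porti, \emph{Infinitesimal projective rigidity under Dehn filling}, Geom. Topol. 15 (2011), 2017--2071.

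\bibitem{HW} C.~D. Hodgson and J.~R. Weeks, \emph{Symmetries, isometries and length spectra of closed hyperbolic three-manifolds}, Experiment. Math. 3 (1994), 261--274.

\bibitem{JM} D.~Johnson and J.~J. Millson, \emph{Deformation spaces associated to compact hyperbolic manifolds}, in Discrete groups in geometry and analysis, Progr. Math. 67, Birkh\"auser, 1987, 48--106.

\bibitem{Kap} M.~Kapovich, \emph{Deformations of representations of discrete subgroups of $\SO(3,1)$}, Math. Ann. 299 (1994), 341--354.

\bibitem{Ko} J.-L. Koszul, \emph{D\'eformations de connexions localement plates}, Ann. Inst. Fourier (Grenoble) 18 (1968), 103--114.

\bibitem{Mon} C.~D. Monroe, \emph{Branched bending in finite-volume hyperbolic manifolds}, arXiv:2604.22004.

\bibitem{Po} J.~Porti, \emph{Dimension of representation and character varieties for two- and three-orbifolds}, Algebr. Geom. Topol. 22 (2022).

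\bibitem{Re} A.~W. Reid, \emph{A non-Haken hyperbolic 3-manifold covered by a surface bundle}, Pacific J. Math. 167 (1995), 163--182.

\bibitem{Ro} J.~Rohlfs, \emph{On the cuspidal cohomology of the Bianchi modular groups}, Math. Z. 188 (1985), 253--269.

\bibitem{Sc} K.~P. Scannell, \emph{Infinitesimal deformations of some $\SO(3,1)$ lattices}, Pacific J. Math. 194 (2000), 455--464.

\bibitem{We} A.~Weil, \emph{On discrete subgroups of Lie groups II}, Ann. of Math. (2) 75 (1962), 578--602.

\end{thebibliography}

\end{document}
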